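\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Fcal}{\mathscr{F}}
\newcommand{\Hcal}{\mathscr{H}}
\newcommand{\Lcal}{\mathscr{L}}
\newcommand{\Mcal}{\mathscr{M}}
\newcommand{\Rcal}{\mathscr{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\Reg}{\mathrm{Reg}}

\begin{document}
\title[]{Hilbert's tenth problem for rings and fields of meromorphic functions of finite iterated order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 03B25; Secondary: 30D35, 11U05}
\keywords{Hilbert's tenth problem, meromorphic functions, iterated order, Pell equations}

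\begin{abstract}
Pasten solved the analogue of Hilbert's tenth problem (HTP) in the negative for the entire functions of order at most a fixed $\rho$. We do so for the ring of all entire functions of finite order, and for every ring of entire functions that contains the variable and whose growth is bounded by a tower of exponentials of fixed height. We also solve HTP in the negative for the fields of meromorphic functions of order at most $\rho$ (any $\rho\ge0$), of finite order, and of finite $k$-iterated order. Finally, we prove that the field of all meromorphic functions on $\C$ has undecidable first order theory. HTP for the ring of all entire functions remains open.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{DPR,Matiyasevich}, no algorithm can tell whether a polynomial equation over $\Z$ has an integer solution. This is the negative solution of Hilbert's tenth problem (HTP). For a ring of functions of a variable $z$, the analogous problem concerns equations with coefficients in $\Z[z]$; equivalently, it asks whether the positive existential theory over $\Lcal_z=\{0,1,z,+,\cdot,=\}$ is decidable. It has long been open for the ring $\Hcal$ of complex entire functions and for its fraction field $\Mcal$, see \cite{PZ}. Inside $\Hcal$, negative solutions are known for polynomials \cite{Denef}, for exponential polynomials of finite order \cite{CGFPPV}, for rings of lacunary functions of finite order \cite{GFP}, and, by work of Pasten \cite{Pasten}, for the ring $\Hcal^\rho$ of functions of order at most $\rho$. The definition of $\Z$ in \cite{Pasten} depends on $\rho$, so it does not cover the ring of all functions of finite order.

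For fields less is known. While non-Archimedean entire functions can be treated over $\Lcal_z$ \cite{LipPhe}, the results on non-Archimedean meromorphic functions \cite{Vidaux} and on complex meromorphic functions of several variables \cite{PV} add a predicate for evaluation at a point. To our knowledge, HTP over $\Lcal_z$ has not been settled for any subfield of $\Mcal$ containing $\C(z)$.

In this work we treat all finite orders at once, go on to functions of infinite order, and pass from rings to fields. Let $T(r,g)$ be the Nevanlinna characteristic of $g\in\Mcal$. Put $\log_0t=t$ and $\log_{k+1}t=\log^+(\log_kt)$, and for each integer $k\ge0$ define
$$
\Mcal_k=\{g\in\Mcal:\log_kT(r,g)=O(\log r)\},\qquad \Hcal_k=\Hcal\cap\Mcal_k.
$$
These are the field of meromorphic functions and the ring of entire functions of \emph{finite $k$-iterated order}. Thus $\Hcal_0=\C[z]$, the ring $\Hcal_1$ consists of all entire functions of finite order, $\Hcal_2$ contains $\exp(\exp z)$, and so on. We also need the field
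$$
\Mcal_{\log}=\{g\in\Mcal:T(r,g)=O((\log r)^2)\},
$$
which contains $\C(z)$ and consists of functions of order $0$. Our main results are the following.

\begin{theorem}\label{ThmRings}
Let $k\ge0$ and let $\Rcal$ be any ring with $\Z[z]\subseteq\Rcal\subseteq\Hcal_k$. Then $\Z$ is positive existentially $\Lcal_z$-definable in $\Rcal$. If $\Q\subseteq\Rcal$, the formula depends only on $k$.
\end{theorem}

\begin{theorem}\label{ThmFields}
Let $k\ge1$ and let $\Fcal$ be any field with $\Mcal_{\log}\subseteq\Fcal\subseteq\Mcal_k$. Then $\Z$ is positive existentially $\Lcal_z$-definable in $\Fcal$, by a formula that depends only on $k$.
\end{theorem}

Together with \cite{DPR,Matiyasevich}, these immediately give:

\begin{theorem}\label{ThmHTP}
HTP with coefficients in $\Z[z]$ has a negative solution for all the rings and fields above. In particular, this holds for $\Hcal_k$ and $\Mcal_k$ for every $k\ge1$, and for the field of meromorphic functions of order at most $\rho$ for every $\rho\ge0$.
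\end{theorem}

The case $k=1$ of Theorem \ref{ThmRings} already covers all the subrings of $\Hcal$ listed above. Our last result has no growth hypothesis. It extends to $\Mcal$ the theorem of R. Robinson \cite{Robinson} that the first order theory of $\Hcal$ is undecidable.

\begin{theorem}\label{ThmFull}
The relation ``$p\in\C$ and $g(p)=0$'' is positive existentially $\Lcal_z$-definable in $\Mcal$, and $\Hcal$ is first order $\Lcal_z$-definable in $\Mcal$. Moreover, $\Z$ is first order definable in $\Mcal$ in the language of rings, without parameters. Hence the first order theory of the field $\Mcal$ is undecidable.
\end{theorem}

We do not settle HTP for $\Hcal$ or $\Mcal$ themselves. Section \ref{SecRemarks} shows where the method stops.

The idea of the proof is as follows. For odd $n$, the $n$-th Chebyshev polynomial is, up to sign, $nX+\cdots$, and its iterates are again polynomials. We ask for finitely many functions that imitate these iterates, with $n$ replaced by a constant $c$. If $c\notin\Z$, each function turns out to be exponentially larger than the one before, so a long enough sequence leaves $\Mcal_k$.

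The twisted conic and elliptic curve that we use, and the recovery of $n$ from the first order behavior of multiplication by $n$, come from Denef \cite{Denef}. The local computation in Lemma \ref{LemmaQ} is analogous to one of Pheidas and Vidaux \cite{PV}. Comparing maps to algebraic groups through their zeros is in the spirit of Corvaja and Noguchi \cite{CN}. Conditions on the parity of poles have been used for other fields, notably in \cite{Pheidas} and in the recent solution of HTP over $\Q$ \cite{OpenAI}.

\section{Chebyshev polynomials and an elliptic analogue}\label{SecCheb}

We handle two cases in parallel: $\kappa=0$ for rings and $\kappa=1/2$ for fields. Put
$$
f(X)=(1-X^2)(1-\kappa^2X^2)
$$
and let $\sn$ be Jacobi's function of modulus $\kappa$, so that $(\sn')^2=f(\sn)$, $\sn(0)=0$ and $\sn'(0)=1$. Its zeros are simple and form a group $\Lambda$.

If $\kappa=0$ then $\sn=\sin$ and $\Lambda=\pi\Z$, and $(\sn,\sn')$ is the universal covering map of the affine curve $Y^2=f(X)$.

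If $\kappa=1/2$ then $(\sn,\sn')$ is the universal covering map of the smooth projective model of $Y^2=f(X)$. We recall from \cite[Ch.~XXII]{WW} that there are $K,K'>0$ such that $\sn$ is an elliptic function of degree $2$ with periods $4K$ and $2iK'$, and
$$
\Lambda=2K\Z+2iK'\Z,\qquad \sn(2K-u)=\sn(u),\qquad \sn(K)=1,\qquad \sn(K+iK')=2.
$$
The values $\pm1,\pm2$ are always taken with multiplicity exactly $2$. The $j$-invariant of $\Lambda$ is
$$
\frac{256(1-\kappa^2+\kappa^4)^3}{\kappa^4(1-\kappa^2)^2}=\frac{35152}{9}.
$$
This is not an algebraic integer, so $\Lambda$ has no complex multiplication \cite[Theorem II.6.1]{Silverman}. Therefore, in both cases,
\begin{equation}\label{EqnNoCM}
c\in\C\ \mbox{ and }\ c\Lambda\subseteq\Lambda\quad\Longrightarrow\quad c\in\Z.
\end{equation}

\begin{lemma}[Multiplication by $n$]\label{LemmaMult}
For each odd integer $n$ there are $R_n,Y_n,G_n\in\C(X)$, with $G_n$ regular at $0$, such that
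$$
f(R_n)=f(X)Y_n^2\quad\mbox{and}\quad R_n=nX+X^2G_n.
$$
If $\kappa=0$, they belong to $\Z[X]$.
\end{lemma}
\begin{proof}
There is a rational function $R_n$ with $\sn(nu)=R_n(\sn u)$. For $\kappa=0$ this is classical, and $R_n$ and $R_n'/n$ are, up to sign, Chebyshev polynomials of the first and second kind. For $\kappa=1/2$ it holds because $\sn(nu)$ has the periods of $\sn$ and, $n$ being odd, is invariant under $u\mapsto2K-u$. Differentiation gives $n\sn'(nu)=R_n'(\sn u)\sn'(u)$. Hence $R_n(0)=0$, $R_n'(0)=n$, and we can take $Y_n=R_n'/n$.
\end{proof}

Let $U\subseteq\C$ be a connected open set and let $F:U\to\C$ be holomorphic. Let
$$
Z_F=\{\tau\in U:F(\tau)\in\Lambda,\ F'(\tau)\ne0\}
$$
be the set of simple zeros of $\sn\circ F$. We call $F$ \emph{full} if $F(Z_F)$ is not contained in any coset of a proper subgroup of $\Lambda$.

\begin{lemma}[Integrality]\label{LemmaInt}
Let $F$ be full and let $c\in\C$. Suppose that a meromorphic function $B$ on $U$ vanishes on $Z_F$ and satisfies $(B')^2=c^2(F')^2f(B)$. Then $c\in\Z$.
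\end{lemma}
\begin{proof}
Fix $\tau_0\in Z_F$. Near $\tau_0$ we can write $B=\sn\circ G$ with $G$ holomorphic and $G(\tau_0)=0$. The differential equation gives $G'=\pm cF'$. Thus $B=\sn(\pm c(F-F(\tau_0)))$ near $\tau_0$, hence on all of $U$. It follows that $c(F(\tau)-F(\tau_0))\in\Lambda$ for every $\tau\in Z_F$. These differences generate $\Lambda$ because $F$ is full, and \eqref{EqnNoCM} applies.
\end{proof}

\section{Growth of meromorphic solutions}\label{SecGrowth}

We use the standard notation of Nevanlinna theory; $N(r,e,g)$ and $\overline N(r,e,g)$ count the $e$-points of $g$ with and without multiplicity. We write $S(r,g)$ for any quantity that is $O(\log T(r,g)+\log r)$ as $r\to\infty$ outside a set of finite measure. For non-constant $g\in\Mcal$ we need the following facts \cite[Ch.~1--2]{Hayman}.
\begin{itemize}
\item[(N1)] $T(r,g)$ is non-decreasing and $N(r,e,g)\le T(r,g)+O(1)$. If $g$ is transcendental then $T(r,g)/\log r\to\infty$, and hence $S(r,g)=o(T(r,g))$ outside a set of finite measure.
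\item[(N2)] $m(r,g'/g)=S(r,g)$.
\item[(N3)] $(s-2)T(r,g)\le\sum_{j=1}^s\overline N(r,e_j,g)+S(r,g)$ for distinct $e_1,\dots,e_s\in\C\cup\{\infty\}$.
\item[(N4)] $T(r,g)=\int_0^r\big(\iint_{|z|\le t}(g^\#)^2\big)\frac{dt}{\pi t}+O(1)$, where $g^\#=|g'|/(1+|g|^2)$.
\end{itemize}

By a \emph{solution} we mean a function $a\in\Mcal$, required to be entire when $\kappa=0$, such that
\begin{equation}\label{EqnMain}
f(a)=d\cdot y^2\quad\mbox{for some }y\in\Mcal,\mbox{ where }d=1\mbox{ or }d=f(z).
\end{equation}
For $\kappa=0$ and $d=f(z)$ this is the Pell equation $a^2-(z^2-1)y^2=1$. For any non-constant meromorphic function $a$ we put
$$
q_a=\frac{(a')^2}{f(a)}.
$$
Note that $q_{a\circ\phi}=(\phi')^2\cdot(q_a\circ\phi)$ and $q_{\sn}=1$. Since $|f(X)|\le(1+|X|^2)^2$, we also have
\begin{equation}\label{EqnSph}
(a^\#)^2\le|q_a|.
\end{equation}

\begin{lemma}\label{LemmaQ}
Let $a$ be a non-constant solution. The poles of $q_a$ are simple and lie among the zeros of $d$. Moreover, $T(r,q_a)=S(r,a)$.
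\end{lemma}
\begin{proof}
A pole $p$ of $q_a$ can only occur where $a$ has a pole or $f(a)$ has a zero. If $a$ has a pole of order $m$ at $p$, then $\kappa=1/2$ and $\ord_pq_a=2m-2\ge0$. If $f(a)$ has a zero of order $m$ at $p$, then $\ord_pq_a=m-2$, and $m$ is even unless $d(p)=0$. This proves the first claim, and so $N(r,\infty,q_a)=O(\log r)$. Finally, $m(r,q_a)=S(r,a)$ by (N2), because $q_a$ equals
$$
-\frac{a'}{a-1}\cdot\frac{a'}{a+1}\qquad\mbox{or}\qquad\frac12\left(\frac{a'}{a+1}-\frac{a'}{a-1}\right)\left(\frac{a'}{a+2}-\frac{a'}{a-2}\right)
$$
according as $\kappa=0$ or $\kappa=1/2$.
\end{proof}

\begin{lemma}[Rational solutions]\label{LemmaRat}
Let $a\in\C(z)$ be a solution with $d=f(z)$ and $a(0)=0$. Then $a'(0)\in\Z$.
\end{lemma}
\begin{proof}
Put $c=a'(0)$; we may assume $c\ne0$. By Lemma \ref{LemmaQ}, $f(z)q_a$ is a polynomial. We claim that it is bounded. If $\kappa=0$, then $a$ is a polynomial and $q_a=O(z^{-2})$ at infinity. If $\kappa=1/2$, put $\tilde a(z)=a(1/z)$. Then $f(\tilde a)$ has even order at $0$, so the computation in Lemma \ref{LemmaQ} shows that $q_{\tilde a}=z^{-4}q_a(1/z)$ is regular at $0$. Thus $q_a=O(z^{-4})$ at infinity, and the claim follows.

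Evaluating at $0$ we get $f(z)q_a=c^2$. Hence $B=a\circ\sn$ satisfies $q_B=c^2$, and it vanishes on $\Lambda$. Lemma \ref{LemmaInt} with $F(\tau)=\tau$ gives $c\in\Z$.
\end{proof}

The next two lemmas provide a supply of simple zeros for transcendental solutions.

\begin{lemma}\label{LemmaSimple}
Let $a$ be a transcendental solution and let $N_1(r)$ be the counting function of its simple zeros. Then $N_1(r)\ge\frac12T(r,a)$ outside a set of finite measure.
\end{lemma}
\begin{proof}
If $e$ is a root of $f$, all but finitely many $e$-points of $a$ are multiple, by \eqref{EqnMain}. Thus $\overline N(r,e,a)\le\frac12T(r,a)+O(\log r)$. Apply (N3) to the values $0,\pm1,\infty$ if $\kappa=0$, and to $0,\pm1,\pm2$ if $\kappa=1/2$. In both cases we get $\overline N(r,0,a)\ge T(r,a)-S(r,a)$. Therefore
$$
N_1(r)\ge2\overline N(r,0,a)-N(r,0,a)\ge T(r,a)-S(r,a).\qedhere
$$
\end{proof}

\begin{lemma}\label{LemmaFull}
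Let $a$ be a transcendental solution. There are a connected open set $U$ and holomorphic maps $\phi,F:U\to\C$ such that $F$ is full and $a\circ\phi=\sn\circ F$.
\end{lemma}
\begin{proof}
If $\kappa=0$ take $U=\C$ and $\phi=\sin$. If $\kappa=1/2$ take $U=\{\Re\tau>1\}$ and $\phi=\exp$. In both cases $d\circ\phi$ is the square of a holomorphic function on $U$. So $a\circ\phi$ is the first coordinate of a holomorphic map from $U$ to the curve uniformized by $(\sn,\sn')$. As $U$ is simply connected, $a\circ\phi=\sn\circ F$ for a non-constant holomorphic $F$.

Suppose $\kappa=0$. Then $F$ is entire, and it takes all but finitely many complex values at some point where $F'\ne0$. This is clear for polynomials, and otherwise (N3) allows at most two exceptions. So $F(Z_F)$ is cofinite in $\pi\Z$, and $F$ is full.

Suppose $\kappa=1/2$. By Bloch's theorem \cite[Ch.~XII]{Conway}, there is an absolute constant $\beta>0$ with the following property: whenever $F'(\tau)\ne0$, the function $F$ maps some open subset of $U$ biholomorphically onto a disc of radius $\beta|F'(\tau)|(\Re\tau-1)$. If these radii are unbounded, one such disc contains three points $\lambda$, $\lambda+2K$, $\lambda+2iK'$ of $\Lambda$, and $F$ is full.

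If the radii are bounded, then $z^2q_a(z)\to0$ as $z\to\infty$, because $z^2q_a(z)=F'(\tau)^2$ for $z=e^\tau$. Since $q_a$ is holomorphic for $|z|>2$, we get $q_a=O(|z|^{-3})$. Now \eqref{EqnSph} and (N4) give $T(r,a)=O(\log r)$, which is impossible for transcendental $a$.
\end{proof}

For $a,b\in\Mcal$ and $c\in\C$, let us write $a\to_cb$ if
$$
b(p)=0\quad\mbox{and}\quad b'(p)=c\,a'(p)\quad\mbox{at every simple zero $p$ of $a$.}
$$
This holds whenever $b=ca+a^2g$ with $g$ regular at the simple zeros of $a$. We can now prove the main analytic result.

\begin{theorem}[Exponential gap]\label{ThmGap}
Let $a$ be a transcendental solution and let $b$ be a non-zero solution. Suppose that $a\to_cb$, where $c=0$ or $c\notin\Z$. Then $b$ is transcendental, and there is $C>0$ such that
$$
T(r,a)\le C\log T(r,b)
$$
outside a set of finite measure.
\end{theorem}
\begin{proof}
By Lemma \ref{LemmaSimple}, $a$ has infinitely many simple zeros. They are zeros of $b\ne0$, so $b$ is transcendental. Consider
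$$
\psi=q_b-c^2q_a.
$$

We first show that $\psi$ is not the zero function. Suppose it is. Then $c\ne0$, since $q_b\ne0$. Take $\phi$ and $F$ as in Lemma \ref{LemmaFull} and put $B=b\circ\phi$. Then $q_B=c^2q_{a\circ\phi}=c^2(F')^2$. Each $\tau\in Z_F$ is a simple zero of $a\circ\phi$, so $\phi(\tau)$ is a simple zero of $a$, and therefore $B(\tau)=0$. Lemma \ref{LemmaInt} gives $c\in\Z$, a contradiction.

At a simple zero $p$ of $a$ we have $a(p)=b(p)=0$, so $\psi(p)=b'(p)^2-c^2a'(p)^2=0$. By Lemmas \ref{LemmaSimple} and \ref{LemmaQ}, outside a set of finite measure we obtain
$$
\tfrac12T(r,a)\le N(r,0,\psi)\le T(r,q_a)+T(r,q_b)+O(1)=O\big(\log T(r,a)+\log T(r,b)+\log r\big).
$$
The terms $\log T(r,a)$ and $\log r$ are $o(T(r,a))$, and the result follows.
\end{proof}

\begin{corollary}\label{CorTower}
Let $k\ge0$, and let $c=0$ or $c\notin\Z$. Let $a_1\to_ca_2\to_c\cdots\to_ca_{k+1}$ be non-zero solutions with $a_1$ transcendental. Then $\log_kT(r,a_{k+1})/\log r\to\infty$. In particular, $a_{k+1}\notin\Mcal_k$.
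\end{corollary}
\begin{proof}
We use induction on $k$, the case $k=0$ being (N1). Let $k\ge1$. By the inductive hypothesis $a_k$ is transcendental, so Theorem \ref{ThmGap} applies to $a_k$ and $a_{k+1}$. For large $r$, the interval $[r,2r]$ is not contained in the exceptional set, so monotonicity gives $T(r,a_k)\le C\log T(2r,a_{k+1})$. Hence
$$
\log_kT(2r,a_{k+1})\ge\log_{k-1}\big(T(r,a_k)/C\big)\ge C'\log_{k-1}T(r,a_k)
$$
for some $C'>0$ and all large $r$.
\end{proof}

\section{Poles of odd order}\label{SecPoles}

In a field, divisibility says nothing about zeros, so we need another way to express the relation $a\to_cb$. In this section $\kappa=1/2$. Consider the formula
$$
\Pi(t):\quad\exists x,x_1,x_2,\quad 1-x^2=(1-t)x_1^2\ \wedge\ 4-x^2=(1+t)x_2^2.
$$
Here and below, equations are turned into $\Lcal_z$-formulas by clearing denominators and moving negative terms to the other side.

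\begin{lemma}\label{LemmaParity}
Let $t\in\Mcal$.
\begin{itemize}
\item[(i)] If $\Pi(t)$ holds in $\Mcal$, then $t$ has no pole of odd order.
\item[(ii)] If $t$ is entire, then $\Pi(t)$ holds in $\Mcal$. If $t$ is a polynomial, then $\Pi(t)$ holds in $\Mcal_{\log}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Suppose that $t$ has a pole of odd order at $p$. Then $1-x^2$ is either the zero function or has odd order at $p$. Its poles have even order, so $x(p)^2=1$. The second equation gives $x(p)^2=4$ in the same way, a contradiction.

(ii) For constant $t$ the equations can be solved in $\C$, with $x=1$ if $t=1$ and $x=2$ otherwise. So assume that $t$ is non-constant.

The function $\theta\mapsto\sn(K+iK'\theta/\pi)$ is even and has period $2\pi$. Hence there is $\Psi\in\Mcal$ with
$$
\Psi(\cos\theta)=\sn(K+iK'\theta/\pi),
$$
and $\Psi(1)=1$, $\Psi(-1)=2$. The cosine has local degree $2$ over $\pm1$ and is unramified elsewhere, while $\sn$ takes the values $\pm1,\pm2$ with multiplicity exactly $2$. So $1-\Psi^2$ has odd order only at $1$, and $4-\Psi^2$ has odd order only at $-1$. A non-zero element of $\Mcal$ with even order everywhere is a square, so there are $\Psi_1,\Psi_2\in\Mcal$ with
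$$
1-\Psi^2=(1-z)\Psi_1^2,\qquad 4-\Psi^2=(1+z)\Psi_2^2.
$$
Take $x=\Psi\circ t$ and $x_j=\Psi_j\circ t$.

Differentiating the definition of $\Psi$ gives $q_\Psi=(K'/\pi)^2/(z^2-1)$. If $t$ is a polynomial, it follows that
$$
q_x=(K'/\pi)^2\frac{(t')^2}{t^2-1}=O(|z|^{-2}).
$$
By \eqref{EqnSph} and (N4) we get $x\in\Mcal_{\log}$. Then $x_1^2$ and $x_2^2$ lie in $\Mcal_{\log}$, and so do $x_1$ and $x_2$.
\end{proof}

We now pass from parity to regularity by means of the formula
$$
\Reg(a,g):\quad\exists s,\quad\Pi(s)\wedge\Pi(as)\wedge\Pi\big((1+as)g\big)\wedge\Pi\big(a(1+as)g\big).
$$

\begin{lemma}\label{LemmaReg}
Let $a,g\in\Mcal$ with $a\ne0$.
\begin{itemize}
\item[(i)] If $\Reg(a,g)$ holds in $\Mcal$, then $g$ is regular at every simple zero of $a$.
\item[(ii)] If $a,g\in\C(z)$ and $g$ is regular at every zero of $a$ in $\C$, then $\Reg(a,g)$ holds in $\Mcal_{\log}$.
\item[(iii)] If $g$ is regular at $p\in\C$, then $\Reg(z-p,g)$ holds in $\Mcal$.
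\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $p$ be a simple zero of $a$. If a function $t$ has a pole at $p$, then $t$ or $at$ has a pole of odd order at $p$. So Lemma \ref{LemmaParity} shows that $s$ and $(1+as)g$ are regular at $p$. Then $1+as$ takes the value $1$ at $p$, and $g$ is regular there.

(ii) Write $a=A/A_0$ and $g=G/G_0$ in lowest terms. As $A$ is coprime to $A_0G_0$, there are polynomials $\alpha,\beta$ with $\alpha A+\beta A_0G_0=1$. For $s=-\alpha A_0$, the four arguments of $\Pi$ are the polynomials $-\alpha A_0$, $-\alpha A$, $\beta A_0G$ and $\beta AG$.

(iii) Write $g=G/G_0$ with $G,G_0$ entire and $G_0(p)=1$. For $s=(G_0-1)/(z-p)$, the four arguments of $\Pi$ are entire.
\end{proof}

\section{Definability of the integers}\label{SecDef}

For $k\ge0$ and either value of $\kappa$, consider the following system in the unknowns $a_j,y_j,g_j$, where $a_0=z$:
\begin{equation}\label{EqnChain}
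f(a_j)=f(z)y_j^2,\qquad a_j=c\,a_{j-1}+a_{j-1}^2g_j\qquad(1\le j\le k+1).
\end{equation}

\begin{lemma}\label{LemmaKey}
Let $c\in\C$. Suppose that \eqref{EqnChain} holds in $\Mcal$ and that:
\begin{itemize}
\item[(i)] each $g_j$ is regular at the simple zeros of $a_{j-1}$;
\item[(ii)] each $a_j$ is entire if $\kappa=0$; and
\item[(iii)] $a_{k+1}\in\Mcal_k$.
\end{itemize}
Then $c\in\Z$.

Conversely, if $c$ is an odd integer, then \eqref{EqnChain} can be solved in $\C(z)$ with each $a_j$ non-constant and each $g_j$ regular at all zeros of $a_{j-1}$. If $\kappa=0$, it can be solved in $\Z[z]$.
\end{lemma}
\begin{proof}
Suppose that $c\notin\Z$. Each $a_j$ is a solution in the sense of \eqref{EqnMain}, and it is non-zero because $f(z)$ is not a square in $\Mcal$. By (i) we have $a_{j-1}\to_ca_j$. In particular $a_1(0)=0$ and $a_1'(0)=c$, so $a_1$ is transcendental by Lemma \ref{LemmaRat}. Now Corollary \ref{CorTower} contradicts (iii).

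For the converse, put $y_0=1$ and use Lemma \ref{LemmaMult} to define
$$
a_j=R_c(a_{j-1}),\qquad y_j=y_{j-1}Y_c(a_{j-1}),\qquad g_j=G_c(a_{j-1}).\qedhere
$$
\end{proof}

We must also force $c$ to be constant. When $\Q\subseteq\Rcal$, only the first paragraph of the next proof is needed.

\begin{lemma}\label{LemmaCon}
Let $\Z[z]\subseteq\Rcal\subseteq\Hcal_k$ be a ring. There is a positive existential formula $\Con(t)$ which holds in $\Rcal$ for all integers and only for constants. One formula works for all $\Rcal$ containing $\Q$.
\end{lemma}
\begin{proof}
Suppose first that there is a prime $\ell$ such that all other primes are invertible in $\Rcal$; if $\Q\subseteq\Rcal$ take $\ell=2$. Let $\Con(t)$ be $\exists s,\ (1+\ell t^2)s=1$. Every integer satisfies it. An entire function satisfying it omits two complex values, so it is constant by Picard's theorem.

Otherwise there are two distinct primes $\ell,\ell'$ that are not invertible in $\Rcal$. Put $y_0=1+t^2$, and let $\Con(t)$ say that there are $x_j,y_j,s_j$ with
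$$
x_j^2-2y_j^2=1,\qquad y_{j-1}^2\mid y_j,\qquad y_j\mid(\ell s_j-1)(\ell's_j-1)\qquad(1\le j\le k+1).
$$
The last condition is a familiar device to ensure $y_j\ne0$ (cf.\ \cite{DL}). By the Chinese remainder theorem, it can be met for every non-zero integer $y_j$. For every non-zero integer $m$, the Pell equation $X^2-2m^4Y^2=1$ has an integer solution with $Y\ne0$. Taking $m=y_{j-1}$ and $y_j=m^2Y$ successively, we see that $\Con(t)$ holds for all $t\in\Z$.

Now suppose that $\Con(t)$ holds for a non-constant $t$. By Picard's theorem $y_0$ has a zero. Hence so does $y_1$, which is therefore non-constant. It is not a polynomial, since otherwise $x_1\pm\sqrt2y_1$ would be units of $\C[z]$. Take $\kappa=0$ and $a_j=\sqrt{-2}\,y_j$. Then $f(a_j)=x_j^2$, so the $a_j$ are non-zero solutions, and $a_j\to_0a_{j+1}$. Corollary \ref{CorTower} gives $y_{k+1}\notin\Hcal_k$, a contradiction.
\end{proof}

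\begin{proof}[Proof of Theorem \ref{ThmRings}]
Take $\kappa=0$. Let $\Phi(c)$ be the positive existential formula saying that $\Con(c)$ holds and that \eqref{EqnChain} is solvable. Conditions (i), (ii) and (iii) of Lemma \ref{LemmaKey} are automatic in $\Rcal$. So $\Phi$ defines a subset of $\Z$ containing the odd integers, and $\Phi(c)\vee\Phi(c+1)$ defines $\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFields}]
Take $\kappa=1/2$. By Picard's theorem, a curve of genus $2$ has no non-constant meromorphic parametrization. So, as in \cite{GFP,Pasten}, the formula
$$
\Con^*(t):\quad\exists s,\ s^2=t^5+1
$$
defines $\C$ in every field between $\C$ and $\Mcal$. Let $\Phi^*(c)$ say that $\Con^*(c)$ holds and that \eqref{EqnChain} can be solved with $\Reg(a_{j-1},g_j)$ for all $j$.

If $\Phi^*(c)$ holds in $\Fcal$, then $c\in\Z$ by Lemmas \ref{LemmaReg}(i) and \ref{LemmaKey}. If $c$ is an odd integer, then Lemmas \ref{LemmaKey} and \ref{LemmaReg}(ii) show that $\Phi^*(c)$ holds in $\Mcal_{\log}$, hence in $\Fcal$. Thus $\Phi^*(c)\vee\Phi^*(c+1)$ defines $\Z$.
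\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFull}]
By Lemma \ref{LemmaReg}, the positive existential formula
$$
V_z(g,p):\quad\Con^*(p)\wedge\exists h,\ \big(g=(z-p)h\wedge\Reg(z-p,h)\big)
$$
holds in $\Mcal$ exactly when $p\in\C$ and $g(p)=0$. Likewise, $\forall p,\ (\Con^*(p)\Rightarrow\Reg(z-p,g))$ defines $\Hcal$.

To define the integers we follow the method of R. Robinson \cite{Robinson}. Let $V_w$ be obtained from $V_z$ by replacing the symbol $z$ with a variable $w$. In the language of rings, consider
$$
\nu(t):\quad\forall w\,\forall g,\ \Big[\Big(V_w(g,0)\wedge\forall p,\ \big(V_w(g,p)\Rightarrow V_w(g,p+1)\big)\Big)\Rightarrow V_w(g,t)\Big].
$$
By induction, $\nu(n)$ holds for $n=0,1,2,\dots$. Conversely, if $\nu(t)$ holds, take $w=z$ and $g=1/\Gamma(-z)$. The zeros of $g$ are exactly the non-negative integers, so $t$ is one of them. Hence $\nu(t)\vee\nu(-t)$ defines $\Z$.
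\end{proof}

\section{Remarks on the ring of all entire functions}\label{SecRemarks}

Here $\kappa=0$. First, the formula $\Phi$ does not define a set of integers in $\Hcal$. For any $c\in\C$, the identities
$$
R(\sin u)=\sin\big(u+(c-1)\sin u\cos u\big),\qquad Y(\sin u)\cos u=\cos\big(u+(c-1)\sin u\cos u\big)
$$
define entire functions $R$ and $Y$ with $f(R)=f(X)Y^2$ and $R=cX+\cdots$. The iterates of $R$ solve \eqref{EqnChain} for every $k$.

Second, a very weak Diophantine growth bound would be enough. Suppose that some positive existentially definable subset $D$ of $\Hcal$ contains the polynomials $R_n$ for all odd $n$ and is contained in some $\Hcal_k$. Adding the condition $a_{k+1}\in D$ to $\Phi$, we obtain from Lemma \ref{LemmaKey} a positive existential definition of $\Z$ in $\Hcal$. We do not know whether such a set $D$ exists.

Finally, extending Theorem \ref{ThmRings} from towers of exponentials to arbitrary growth bounds would already solve HTP for $\Hcal$. Indeed, choose witnesses for each of the countably many positive existential $\Lcal_z$-sentences true in $\Hcal$. Some function $\varphi(r)\ge r$ eventually dominates the characteristic of each of these witnesses. The ring $\{g\in\Hcal:T(r,g)=O(\varphi(r))\}$ then has the same positive existential theory as $\Hcal$.

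\end{document}
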